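\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{la}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Spec}{Spec}
\def \P {{\mathbb P}}
\def \A {{\mathbb A}}
\def \F {{\mathbb F}}
\def \Z {{\mathbb Z}}
\def \E {{\mathcal E}}
\def \cG {{\mathcal G}}
\def \cL {{\mathcal L}}
\def \cO {{\mathcal O}}

\begin{document}
\title{Embedding problems and a relative Riemann existence theorem in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal affine variety of any positive dimension over an algebraically closed field of characteristic $p$, and let $Z$ be a proper closed subset. We determine the kernel of $\pi_1(X-Z) \to \pi_1(X)$: it is the free profinite product of the local groups along the connected components of the inverse image of $Z$ in the universal cover of $X$. This follows from an existence theorem for branched covers. Every compatible system of local solutions to a finite embedding problem for $\pi_1(X-Z)$, tame or wild, is induced by a proper global solution after a finite \'etale base change of $X$, without additional branching.
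\end{abstract}

\maketitle

\section{Introduction.}

The purpose of this paper is to prove a form of Riemann's existence theorem in characteristic $p$ that allows wild ramification and holds in all dimensions.

Over $\mathbb C$, the fundamental group of the affine line with finitely many points removed is the free product of suitably chosen inertia groups at those points. Thus a branched cover can be specified by arbitrary local data. Over an algebraically closed field $k$ of characteristic $p>0$, even the fundamental group of the affine line has no known description. So we ask a relative question. If $X$ is an affine $k$-variety and $U = X-Z$ is a dense open subset, what does $\pi_1(U)$ add to $\pi_1(X)$?

Our main result (Theorem~\ref{main}) answers this for every normal $X$ and every $Z$. The kernel $N$ of $\pi_1(U) \to \pi_1(X)$ is a free profinite product. There is one factor for each connected component of the inverse image of $Z$ in the universal cover of $X$, namely a decomposition group of that component. If $X$ is a curve, the factors are full local Galois groups (Corollary~\ref{points}). If $Z$ is a smooth divisor in a smooth variety and only tame ramification is allowed along it, the factors are procyclic, whatever the dimension (Corollary~\ref{tame}). In characteristic zero the analogous assertion already fails for the affine plane.

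In terms of covers, the content is an existence theorem (Theorem~\ref{ret}). Suppose that a $G$-Galois cover of $U$ and a surjection $\Gamma \to G$ of finite groups are given. Suppose also that the cover has been lifted to $\Gamma$ \'etale locally on $X$, by lifts that are locally isomorphic on overlaps. No cocycle condition is imposed. Then over some connected finite \'etale cover $X' \to X$ there is a connected $\Gamma$-Galois cover that dominates the given one, is branched only over $Z$, and has exactly the prescribed local structure. For example, along a strict normal crossings divisor one may prescribe any tame inertia generators, provided that they commute when the corresponding components meet (Corollary~\ref{snc}). The passage to $X'$ cannot be avoided, and our results do not describe $\pi_1(X)$ itself.

The starting point is the paper of Harbater and Stevenson \cite{HS}. They sought a freeness property of fundamental groups of affine curves that would account for the freeness of the absolute Galois group of the function field (\cite{Ha95}, \cite{Po95}). They proved that these groups are almost $\omega$-free, meaning that each finite embedding problem is properly solvable on some open subgroup. This is the case of Theorem~\ref{ret} in which $X$ is a curve and $Z$ is empty. Later work on curves produced free normal subgroups (\cite{Ku09}, \cite{BK}) and gave control of the open subgroup \cite{Ku14}. The closest results on prescribing local behavior are the theorem of Katz and Gabber \cite{Ka}, and Tamagawa's construction of finite \'etale quasi-sections over affine curves over finite fields \cite{Ta}. In higher dimensions, Achinger \cite{Ac} proved that connected affine $\F_p$-schemes are $K(\pi,1)$ spaces. The shape of our main theorem is modeled on the number-theoretic form of Riemann's existence theorem \cite[\S 10.5]{NSW}, and on the free product theorems of Pop \cite{Po96} and Haran, Jarden and Pop \cite{HJP}.

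The paper is organized as follows. Section~\ref{gerbes} shows that gerbes on affine $\F_p$-schemes acquire sections over finite \'etale covers. Section~\ref{solve} applies this to the gerbe of local solutions to an embedding problem, and shows how to make the resulting solution proper. Section~\ref{mainsec} deduces the free product decomposition and compares it with characteristic zero.

\medskip

{\it Terminology and Notation:}
A {\it finite embedding problem} for a profinite group $\Pi$ is a pair $\E = (\alpha:\Pi \to G,\ f:\Gamma \to G)$ of surjections with $\Gamma$ finite. A {\it proper solution} on a subgroup $\Pi'$ is a surjection $\beta:\Pi' \to \Gamma$ with $f\beta = \alpha|_{\Pi'}$. Homomorphisms of profinite groups are continuous, and subgroups are closed. A {\it finite \'etale cover} is a finite \'etale surjection. An {\it \'etale neighborhood} of a closed subscheme is an \'etale morphism that is an isomorphism over that subscheme.

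A {\it gerbe} on a scheme $X$ is a stack in groupoids $\cG$ on the small \'etale site that locally has objects, any two of which are locally isomorphic. It is {\it constructible} if the automorphism sheaves of its objects are constructible. For an $X$-scheme $Y$, we write $\cG(Y)$ for the groupoid of sections of the pullback of $\cG$ to $Y$.

\section{Splitting gerbes by \'etale covers.} \label{gerbes}

In this section we prove Theorem~\ref{split}. A section of the given gerbe is first found over a ramified cover, obtained by adjoining roots of monic polynomials. That cover is then moved, one step at a time, to an \'etale one.

We use three facts about a constructible gerbe $\cG$.
\begin{enumerate}
\item[(i)] The functor $\cG(-)$ takes filtered inverse limits of affine schemes to direct limits \cite[VII, \S 2]{Gi}.
\item[(ii)] Sections over two closed subschemes can be glued along an isomorphism over the intersection. Likewise, a section over an \'etale neighborhood of a closed subscheme can be glued to a section over the open complement, along an isomorphism over their fibre product. (Both hold for any stack on the \'etale site.)
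\item[(iii)] If $(B,I)$ is a henselian pair, then $\cG(\Spec B) \to \cG(\Spec B/I)$ is an equivalence. This is Gabber's affine base change theorem in its form for stacks (\cite[\S 5]{Ga}; see also \cite{HHW}).
\end{enumerate}

\begin{la} \label{spread}
Let $\cG$ be a constructible gerbe on a Noetherian affine scheme $Y$. Let $W \subset Y$ be closed, let $W' \to W$ be a finite \'etale cover, and let $s \in \cG(W')$. Then there are an affine \'etale neighborhood $V \to Y$ of $W$, a finite \'etale cover $V' \to V$ extending $W'$, and an object of $\cG(V')$ extending $s$.
\end{la}

\begin{proof}
The cover $W'$ lifts to the henselization of $Y$ along $W$, and the lifted cover is henselian along $W'$. So $s$ extends to it by (iii). Now apply (i).
\end{proof}

The next lemma combines the usual method of contracting components of a relative curve \cite[\S 6.7]{BLR} with the device of perturbing a $p$-th power, which goes back to Abhyankar and is used in \cite{Ke} and \cite{Ta}.

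\begin{la} \label{move}
Let $X = \Spec A$ be a Noetherian $\F_p$-scheme, and let $D \subset \A^1_X$ be defined by a monic polynomial of positive degree. Let $V \to \A^1_X$ be an affine \'etale neighborhood of $D$. Then some open subset $V^0 \subset V$ containing $D$ admits an $X$-morphism $w:V^0 \to \A^1_X$ that is a finite \'etale cover.
\end{la}

\begin{proof}
By Zariski's Main Theorem, $V$ is open in a scheme $\bar V$ that is finite over $\P^1_X$. Since $D$ is finite over $X$, it is closed in $\bar V$. It is an effective Cartier divisor with a global equation on $V$, so there are exact sequences
\[ 0 \to \cO((m-1)D) \to \cO(mD) \to \cO_D \to 0. \]
As $D$ is affine, the maps $H^1(\bar V,\cO((m-1)D)) \to H^1(\bar V,\cO(mD))$ are surjective. These $A$-modules are Noetherian, so the maps are bijective for large $m$. For such an $m$, some global section of $\cO(mD)$ generates this sheaf along $D$. Together with the section $1$, it defines $h:\bar V \to \P^1_X$ with $h^{-1}(\infty) = D$ as sets.

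The set $h(\bar V - V)$ is closed in $\P^1_X$ and misses $\infty$. Hence it is finite over $X$, and some monic polynomial of positive degree vanishes on it. After composing $h$ with that polynomial, we may assume that $V^0 := h^{-1}(\P^1_X - \{0\})$ lies in $V$. The morphism $u = 1/h: V^0 \to \A^1_X$ is proper and $V^0$ is quasi-affine, so $u$ is finite.

Let $t$ be the function on $V^0$ given by the original \'etale map to $\A^1_X$. It satisfies an equation
\[ t^n + c_1(u)t^{n-1} + \cdots + c_n(u) = 0, \qquad c_i \in A[u]. \]
Take a power $q>1$ of $p$ that exceeds the degrees of all the $c_i$, and put $w = t-u^q$. Substituting $t = w+u^q$ gives a monic equation for $u$ over $A[w]$, so $w$ is finite. It is \'etale because $dw = dt$. Its image is open and closed and meets every fibre of $\A^1_X \to X$, so it is surjective.
\end{proof}

A ring is {\it absolutely integrally closed} if every monic polynomial of positive degree over it has a root. We use the following from \cite[Tag 0DCK]{St}. Quotients and localizations of such a ring $B$ have the same property, and the local rings of $B$ are strictly henselian. Moreover $(B,I)$ is a henselian pair as soon as $I$ lies in the Jacobson radical and $B \to B/I$ is bijective on idempotents. The use of these rings below follows \cite{Ga}. In part (b), the reduction to two open sets is adapted from the treatment of abelian cohomology in \cite{St}, and the use of Picard groups comes from the theory of Skolem problems \cite{MB}.

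\begin{la} \label{aic}
Let $B$ be an absolutely integrally closed $\F_p$-algebra.
\begin{enumerate}
\item[(a)] The henselization of $B$ along any ideal $I$ is absolutely integrally closed.
\item[(b)] Every finite \'etale cover of $\Spec B$ has a section.
\end{enumerate}
\end{la}

\begin{proof}
(a) For each finite decomposition $B/I = \prod B/I_j$, form $\prod (1+I_j)^{-1}B$. Let $B'$ be the direct limit of these rings under refinement. Then $B'$ is absolutely integrally closed and ind-\'etale over $B$, and $B'/IB' = B/I$. The ideal $IB'$ lies in the Jacobson radical, and the idempotents of $B/I$ lift to $B'$. So $B'$ is henselian along $IB'$, and is therefore the henselization.

(b) It suffices to show that a torsor under a finite group $G$ is trivial. Let $J$ be the set of $a \in B$ such that it is trivial over $B[1/a]$. Since the local rings are strictly henselian, $J$ lies in no prime ideal. Also $BJ \subset J$. So we need only show that $a,b \in J$ implies $a+b \in J$. After inverting $a+b$ and rescaling, we may assume that $a+b=1$ and $B \ne 0$.

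The torsor is now obtained by gluing two trivial torsors along a locally constant function $\Spec B[1/ab] \to G$. Choose an injection of sets $G \to \F_q$ and an embedding $\F_q \subset B$. The gluing function becomes an element $z \in B[1/ab]$ with $z^q = z$. For large $n$, the element $(ab)^n z$ comes from some $y \in B$ with $y^q = (ab)^{n(q-1)}y$. Hence the gluing function, and with it the torsor, descends to the subring $B_0 = \F_q[a,y]$. This ring has dimension at most one.

Let $C$ be the finite \'etale $B_0$-algebra of the descended torsor, with generators $c_0,\dots,c_s$. Put $r(t) = \sum c_it^i \in C[t]$, and let $\delta \in B_0[t]$ be the discriminant of its characteristic polynomial. Over any geometric point of $\Spec B_0$, the $|G|$ images of $r(t)$ are distinct polynomials. So $\delta$ is non-zero in every fibre, and there is a closed subscheme $\Delta \subset \P^1_{B_0}$, finite over $B_0$, that contains the zeros of $\delta$ and the section $\infty$. Now $\Delta$ is affine of dimension at most one and of finite type over $\F_p$, so its Picard group is torsion. Thus for a suitable large $d$, the sheaf $\cO(d)|_\Delta$ has a nowhere vanishing section that lifts to $\P^1_{B_0}$. This gives a monic $h \in B_0[t]$ of degree $d$ such that $\delta$ is a unit modulo $h$.

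Let $t_0 \in B$ be a root of $h$. Then $\delta(t_0)$ is a unit, so $C \otimes_{B_0} B$ is generated by $r(t_0)$ and is defined by its characteristic polynomial. A root of that polynomial in $B$ gives a section.
\end{proof}

Let $\cG$ be a constructible gerbe on $X$, let $W \subset X$ be closed, and let $s \in \cG(W)$. We write $\cG_s$ for the stack of objects of $\cG$ equipped with an isomorphism to $s$ over $W$. It agrees with $\cG$ away from $W$, and its stalks on $W$ are trivial. It is again a constructible gerbe.

\begin{thm} \label{split}
Let $\cG$ be a constructible gerbe on a Noetherian affine $\F_p$-scheme $X$. Then $\cG(X')$ is non-empty for some finite \'etale cover $X' \to X$. If $W \subset X$ is closed and $s \in \cG(W)$, then the cover and the section may be chosen so that the section extends the pullback of $s$.
\end{thm}

When the band is abelian and locally constant, the first assertion is the degree two case of Achinger's theorem \cite{Ac}.

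\begin{proof}
The second assertion is the first one applied to $\cG_s$. Write $X = \Spec A$. By a {\it tower} over $A$ we mean an algebra obtained by finitely many steps $R \to R[t]/(h)$, with $h$ monic of positive degree. Adjoining roots of all such polynomials, and repeating this countably often, gives an absolutely integrally closed ring $A^+$ that is a filtered direct limit of towers.

We claim that $\cG$ has a section over $Y^+ := Y \times_X \Spec A^+$ for every reduced closed $Y \subset X$. By Noetherian induction, we may assume that $Y$ is non-empty and that the claim holds for its proper closed subsets. Choose a non-empty principal open set $\{a \ne 0\} \subset Y$ with a finite \'etale cover over which $\cG$ has an object with locally constant automorphism sheaf. Over any scheme mapping to this open set, the isomorphisms between two sections of $\cG$ form a finite \'etale cover. Write $Y^+ = \Spec B$, and let $B^h$ be the henselization of $B$ along $aB$. There is a section over $B^h$, by the inductive hypothesis and (iii). There is a section over $B[1/a]$, by Lemma~\ref{aic}(b). These two are isomorphic over $B^h[1/a]$, by both parts of Lemma~\ref{aic}. By (i) and (ii) they glue, and the claim follows.

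By the claim and (i), $\cG$ has a section over some tower $X_n \to \cdots \to X_1 \to X$. We finish by induction on $n$, the case $n=0$ being trivial. The inductive hypothesis, applied over $X_1$, gives a section over a finite \'etale cover of $X_1$. View $X_1$ as a divisor in $\A^1_X$. By Lemma~\ref{spread}, there is a section over a finite \'etale cover $V'$ of an affine \'etale neighborhood $V$ of this divisor. Take $w:V^0 \to \A^1_X$ as in Lemma~\ref{move}. Then $w^{-1}(0)$ is a finite \'etale cover of $X$, and we let $X'$ be its inverse image in $V'$.
\end{proof}

\section{Solving embedding problems with prescribed branching.} \label{solve}

We now turn Theorem~\ref{split} into an existence theorem for connected covers. For the rest of the paper, $k$ is an algebraically closed field of characteristic $p$, and $X = \Spec A$ is an irreducible normal affine $k$-variety of positive dimension. We fix a closed subset $Z \ne X$ and put
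\[ U = X-Z, \qquad \Pi = \pi_1(U), \qquad N = \ker(\Pi \to \pi_1(X)). \]
The open subgroups of $\Pi$ that contain $N$ correspond to the pointed connected finite \'etale covers of $X$. For an $X$-scheme $V$ we write $V_U = V \times_X U$.

Call a normal subgroup of a profinite group {\it thick} if it is an intersection of fewer than $|k|$ open normal subgroups. If $k$ is countable, this just means that it is open. We need the following version of Hilbert's irreducibility theorem.

\begin{la} \label{hilbert}
Let $F$ be a separable algebraic extension of $k(X)$ generated by fewer than $|k|$ elements. If $P \to \A^1_F$ is a connected finite \'etale cover, then its fibre over $t=g$ is connected for some $g \in A$.
\end{la}

\begin{proof}
Let the function field of $P$ be defined by an irreducible $Q \in F[t,y]$ that is monic and separable in $y$. It suffices to make $Q(g,y)$ separable and irreducible. If $k$ is countable, then $F/k(X)$ is finite, and this is possible because $A$ is a Hilbertian ring \cite[Proposition~13.4.1 and Corollary~12.2.3]{FJ}.

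Otherwise $X$, $F$ and $Q$ are defined over an algebraically closed subfield $k_0 \subset k$ of smaller cardinality. Thus $A = A_0 \otimes_{k_0} k$ and $F = F_0k$, where $F_0 \supset A_0$ is linearly disjoint from $k$ over $k_0$ and contains the coefficients of $Q$. Choose a non-constant $x \in A_0$, and choose $a,b \in k$ algebraically independent over $k_0$. The elements $t$ and $x$ of the field $E = F_0(t)[y]/(Q)$ are algebraically independent over $k_0$. By Bertini's theorem \cite[Th\'eor\`eme~6.3]{Jo}, the inverse image of the generic line under a dominant map from an irreducible $k_0$-variety to $\A^2$ is geometrically irreducible. Apply this to the line $t = a+bx$ and to models of the finitely generated subfields of $E$ containing $t$ and $x$. It shows that the separable polynomial $Q(a+bx,y)$ is irreducible over $F_0k$.
\end{proof}

Let $\E = (\alpha:\Pi \to G,\ f:\Gamma \to G)$ be a finite embedding problem. Put $K = \ker f$, and let $Y \to U$ be the $G$-Galois cover given by $\alpha$. A {\it lift over} an $X$-scheme $V$ is a $\Gamma$-torsor $P \to V_U$, not necessarily connected, with an isomorphism of $G$-torsors $P/K \cong Y \times_U V_U$. The lifts form a stack $\cL$ on the \'etale site of $X$.

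A {\it branch datum} for $\E$ is a global section $\lambda$ of the sheaf of local isomorphism classes of $\cL$. Thus it is given by lifts over the members $V_a$ of an \'etale covering of $X$ that become isomorphic \'etale locally on each $V_a \times_X V_b$. Since any two lifts are locally isomorphic over $U$, this is information along $Z$ only. In particular, a lift over the henselization $X^h$ of $X$ along $Z$ descends to an \'etale neighborhood of $Z$ and determines a branch datum.

\begin{thm} \label{ret}
Let $\E$ be a finite embedding problem for $\Pi$, and let $\lambda$ be a branch datum for $\E$.
\begin{enumerate}
\item[(a)] There are a connected finite \'etale cover $X' \to X$ and a proper solution $\beta$ to $\E$ on $\Pi' = \pi_1(X'_U)$ whose branch datum is the pullback of $\lambda$.
\item[(b)] If $\lambda$ comes from a lift over $X^h$, then the solution may be chosen to be isomorphic to that lift over $X' \times_X X^h$.
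\item[(c)] If $R$ is a thick normal subgroup of $\Pi$ contained in $\ker\alpha$, then in both (a) and (b) we may also require that $\beta(R \cap \Pi') = K$.
\end{enumerate}
\end{thm}

\begin{proof}
The lifts that are locally of class $\lambda$ form a gerbe $\cL^\lambda \subset \cL$. It is constructible. Indeed, let $P$ be a lift over $V$, and let $\nu:\bar P \to V$ be the normalization of $V$ in $P$. Then $\nu$ is finite, and the automorphism sheaf of the lift is a subsheaf of $\nu_*K$.

For (a), put $\cG = \cL^\lambda$. For (b), put $\cG = (\cL^\lambda)_s$, where $s \in \cL^\lambda(Z)$ is the restriction of the given lift. By (iii), an isomorphism with $s$ over $X' \times_X Z$ extends over $X' \times_X X^h$. So in both cases we seek a section of $\cG$ over some $X'$ whose $\Gamma$-torsor is connected and satisfies (c). If no $R$ is given, take $R = \ker\alpha$. Note that a section of $\cG$ over a $U$-scheme is simply a lift over that scheme.

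By Theorem~\ref{split}, $\cG$ has a section over a finite \'etale cover $X_1 \to X$, say of degree $n$. We will place it in a one-parameter family with large monodromy. Every finite group is a Galois group over $k(t)$ \cite{Ha95}. So there are an open set $C \subset \A^1_k$ containing $0$ and a connected \'etale Galois cover $C_2 \to C$ with group $K \times \Z/n\Z$. Let $C_1 = C_2/K$. Choose $x_0 \in U(k)$ and a point $y_0 \in Y$ over it. This choice identifies lifts with $K$-torsors, on schemes lying over $x_0$. Consider the closed subscheme
\[ W = (X \times \{0\}) \cup (\{x_0\} \times C) \subset X \times C. \]
Glue $X_1$ to $C_1$ along their fibres over $(x_0,0)$, each of which has $n$ points. This gives a finite \'etale cover $W' \to W$. The section over $X_1$ and the $K$-torsor $C_2 \to C_1$ are isomorphic at each of those $n$ points, so they glue to an object of $\cG(W')$.

Lemma~\ref{spread} extends this object to a finite \'etale cover $V'$ of an affine \'etale neighborhood $V \to X \times C$ of $W$. In particular, $V$ is an \'etale neighborhood of $X \times \{0\}$ in $\A^1_X$, and its fibre over $x_0$ is $C$. Take $w:V^0 \to \A^1_X$ as in Lemma~\ref{move}, and let $V'' \subset V'$ be the inverse image of $V^0$. Via $w$, the scheme $V''$ is a finite \'etale cover of $X \times \A^1$. It carries a section of $\cG$, with underlying lift $P \to V''_U$. The composition
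\[ P \to P/K = Y \times_U V''_U \to Y \times \A^1 \]
is a finite \'etale cover. Its restriction to $\{y_0\} \times \A^1$ is a non-empty open subset of $C_2$, and so is connected. Consequently $P \times_Y Y'$ is connected for every connected finite \'etale cover $Y' \to Y$, because each of its components surjects onto $Y' \times \A^1$. Being normal, it is irreducible.

Let $F \supset k(Y)$ be the Galois extension of $k(X)$ with group $\Pi/R$. By the above, $P \times_Y \Spec F$ is a connected finite \'etale cover of $\A^1_F$. Choose $g \in A$ as in Lemma~\ref{hilbert}, and let $X' \subset V''$ be the inverse image of the graph of $g$. Then $X'$ is a finite \'etale cover of $X$ and carries a section of $\cG$. Its lift $P'$ has the property that $P' \times_Y \Spec F$ is connected. Hence $P'$ and $X'$ are connected, and $P'$ defines a proper solution $\beta$ on $\Pi'$. Finally, the connectedness of the $K$-torsor $P' \times_Y \Spec F \to X' \times_X \Spec F$ says that $\beta(R \cap \Pi') = K$.
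\end{proof}

Conversely, a solution over $X'$ gives a branch datum over $X'$. So, up to \'etale base change, local compatibility is the only obstruction. A branch datum always exists if $f$ splits. One also exists if $X$ is a curve, since the absolute Galois group of $k((x))$ is projective.

We next restate part (b) in terms of groups. Let $Z_1,\dots,Z_r$ be the connected components of $Z$, and let $X_i^h$ be the henselization of $X$ along $Z_i$. This scheme is Noetherian, normal and connected, so $U_i^h := X_i^h \times_X U$ is connected. After choosing base points, let $D_i \subset \Pi$ be the image of $\pi_1(U_i^h)$. We call it a {\it decomposition group} of $Z_i$.

\begin{cor} \label{decomp}
Let $\E$ and $R$ be as in Theorem~\ref{ret}, and let $\psi_i:D_i \to \Gamma$ be homomorphisms with $f\psi_i = \alpha|_{D_i}$. Then $\E$ has a proper solution $\beta$ on an open subgroup $\Pi' \supset N$ such that $\beta(R \cap \Pi') = K$ and the following holds. For each $i$ and each $\pi \in \Pi$, there is a $c \in \Gamma$ with $f(c) = \alpha(\pi)$ and
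\[ \beta(\pi g\pi^{-1}) = c\,\psi_i(g)\,c^{-1} \qquad \text{for all } g \in D_i \cap \pi^{-1}\Pi'\pi. \]
\end{cor}

\begin{proof}
The $\psi_i$ define a lift over $X^h = \bigsqcup X_i^h$, and we apply Theorem~\ref{ret}(b),(c) to it. The components of $X' \times_X U_i^h$ correspond to the double cosets $\Pi'\pi D_i$. The displayed formula expresses the isomorphism of the two lifts over such a component.
\end{proof}

For tame ramification, part (a) takes a classical form. Fix a compatible system of primitive roots of unity in $k$, so that tame inertia groups have canonical generators.

\begin{cor} \label{snc}
Suppose that $X$ is smooth and that $Z$ is a strict normal crossings divisor with irreducible components $E_1,\dots,E_m$. Let $g_1,\dots,g_m$ be elements of order prime to $p$ in a finite group $\Gamma$, such that $g_i$ and $g_j$ commute whenever $E_i$ meets $E_j$. Then some connected finite \'etale cover of $X$ has a connected normal $\Gamma$-Galois cover that is \'etale away from $Z$ and is tame along each divisor over $E_j$, with canonical inertia generator conjugate to $g_j$.
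\end{cor}

\begin{proof}
Take $G=1$, and choose $n$ prime to $p$ with $g_j^n=1$ for all $j$. Near a point $x$, let $z_j$ be local equations for the components through $x$. Adjoining their $n$-th roots gives a torsor under a product of copies of $\mu_n$. Push it out to $\Gamma$ by means of the commuting elements $g_j$. Since units have $n$-th roots \'etale locally, these torsors form a branch datum. Now apply Theorem~\ref{ret}(a).
\end{proof}

\section{Main Theorem} \label{mainsec}

We keep the notation of Section~\ref{solve}, and put
\[ L_i = N \cap D_i, \qquad T_i = \Pi/ND_i, \qquad T = T_1 \sqcup \cdots \sqcup T_r. \]
The profinite space $T$ is the set of connected components of the inverse image of $Z$ in the universal cover of $X$. Let
\[ \Phi = \coprod_{i=1}^r \ \coprod_{T_i} L_i \]
be the free profinite product of copies of $L_i$ indexed by the spaces $T_i$. By definition, a homomorphism $\psi$ from $\Phi$ to a profinite group is the same as a continuous map $(t,g) \mapsto \psi(t,g)$ on $\bigsqcup (T_i \times L_i)$ that is a homomorphism in $g$ for each $t$.

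A {\it section} is a continuous map $\gamma:T \to \Pi$ with $\gamma(t)ND_i = t$ for $t \in T_i$. Sections exist, because the projection from a profinite group to any coset space has a continuous right inverse \cite[I, \S 1.2]{Se}. Each section defines a homomorphism
\[ \phi_\gamma:\Phi \to N, \qquad \phi_\gamma(t,g) = \gamma(t)\,g\,\gamma(t)^{-1}. \]

\begin{thm} \label{main}
Let $X$ be an irreducible normal affine variety of positive dimension over an algebraically closed field of characteristic $p$, and let $Z \ne X$ be closed. Then there is a section $\gamma$ for which $\phi_\gamma$ is an isomorphism
\[ \coprod_{i=1}^r \ \coprod_{T_i} L_i \ \cong \ \ker\bigl(\pi_1(X-Z) \to \pi_1(X)\bigr). \]
\end{thm}

The proof is a back-and-forth argument of the kind used in Iwasawa's freeness criterion and in \cite{HJP}. An {\it approximation} is a pair $(M,\gamma)$, where $M$ is a thick normal subgroup of $N$ and $\gamma$ is a section such that $\phi_\gamma$ induces a surjection $\Phi \to N/M$. We say that $(M',\gamma')$ {\it refines} $(M,\gamma)$ if $M' \subset M$ and $\gamma'(t) \in M\gamma(t)$ for all $t$. In that case $\phi_\gamma$ and $\phi_{\gamma'}$ agree modulo $M$. The first lemma below will give surjectivity, and the second will give injectivity.

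\begin{la} \label{forth}
Let $N_1$ be an open normal subgroup of $N$. Every approximation $(M,\gamma)$ is refined by an approximation $(M',\gamma')$ with $M' = M \cap N_1$.
\end{la}

\begin{proof}
A finite \'etale cover of $U$ that splits over the strict henselization at every closed point of $Z$ extends to a finite \'etale cover of $X$. The corresponding local fundamental groups map into conjugates of the $L_i$. Hence $N$ is generated by the $\Pi$-conjugates of the $L_i$. Since $D_i$ normalizes $L_i$, each such conjugate is $N$-conjugate to some $\gamma(t)L_i\gamma(t)^{-1}$.

Let $\bar L_t$ be the image of $\gamma(t)L_i\gamma(t)^{-1}$ in $N/M'$, and put $\bar M = M/M'$, a finite group. Let $J$ be generated by the $\bar M$-conjugates of all the $\bar L_t$. Then $J\bar M = N/M'$ and $\bar M$ normalizes $J$. So $J$ is normal, and $J = N/M'$ by the previous paragraph.

The image of $\bar L_t$ in any finite quotient of $N/M'$ is locally constant in $t$. Since $M'$ is thick, there is a thick normal subgroup $R$ of $\Pi$ such that $\bar L_t$ depends only on the $R$-orbit of $t$. Take a non-zero $a \in A$ that vanishes on $Z$. For each $g \in A$, the cover $y^p - y = ag$ is \'etale over $X$ and split over $Z$. So it defines a character $\Pi \to \Z/p\Z$ that kills $N$ and every $D_i$. By Lemma~\ref{hilbert}, we can choose $g$ so that this character is non-trivial on $R$. Replacing $R$ by the kernel of the character on $R$ and repeating, we obtain a homomorphism $\chi:\Pi \to (\Z/p\Z)^e$ with $p^e \ge |\bar M|$ that kills $N$ and the $D_i$ and is surjective on $R$.

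Thus $\chi$ induces a continuous map on $T$ that is surjective on each $R$-orbit. It follows that there is a locally constant map $n:T \to M$ that takes every value modulo $M'$ on each $R$-orbit. Put $\gamma'(t) = n(t)\gamma(t)$. The image of $\phi_{\gamma'}$ in $N/M'$ contains every $\bar M$-conjugate of every $\bar L_t$, so it is all of $N/M'$.
\end{proof}

\begin{la} \label{back}
Let $\Phi_1$ be an open normal subgroup of $\Phi$. Every approximation $(M,\gamma)$ is refined by an approximation $(M',\gamma')$ such that $M'$ is open in $M$ and the kernel of the induced map $\Phi \to N/M'$ lies in $\Phi_1$.
\end{la}

\begin{proof}
Let $\hat\Gamma$ be the quotient of $\Phi$ by $\Phi_1 \cap \ker(\Phi \to N/M)$. It maps onto $N/M$ with a finite kernel $K$. Divide $\hat\Gamma$ by an open normal subgroup that meets $K$ trivially. This gives a surjection $f:\Gamma \to G$ of finite groups, with kernel $K$, such that $\hat\Gamma = \Gamma \times_G (N/M)$. Let $\psi:\Phi \to \Gamma$ and $\alpha:N \to G$ be the resulting surjections, so that $f\psi = \alpha\phi_\gamma$.

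We first descend these data to a finite \'etale cover of $X$. By compactness, we can successively choose open normal subgroups $\Pi_a$, $\Pi_b$, $\Pi_1$ of $\Pi$ such that:
\begin{enumerate}
\item[(1)] $\alpha$ kills $N \cap \Pi_a$, and $\psi(t,\cdot)$ kills $L_i \cap \Pi_a$ for all $i$ and all $t \in T_i$;
\item[(2)] $\Pi_b \subset \Pi_a$, and $N\Pi_b \cap D_i \subset L_i(D_i \cap \Pi_a)$ for all $i$;
\item[(3)] $N \subset \Pi_1 \subset N\Pi_b$, and both $\psi(t,\cdot)$ and $\gamma(t)\Pi_b$ depend only on the $\Pi_1$-orbit of $t$.
\end{enumerate}
Extend $\alpha$ to $N\Pi_a \supset \Pi_1$ by making it trivial on $\Pi_a$. Likewise extend $\psi(t,\cdot)$ to $L_i(D_i \cap \Pi_a) \supset D_i \cap \Pi_1$ by making it trivial on $D_i \cap \Pi_a$.

Let $X_1 \to X$ be the cover corresponding to $\Pi_1$. The connected components of $X_1 \times_X Z$ correspond to the $\Pi_1$-orbits in $T$. Choose a representative $t$ of each orbit. If $t \in T_i$, then $\gamma(t)(D_i \cap \Pi_1)\gamma(t)^{-1}$ is a decomposition group of that component, and $\gamma(t)g\gamma(t)^{-1} \mapsto \psi(t,g)$ is a homomorphism on it that lifts $\alpha$. Choose a thick normal subgroup $R$ of $\Pi_1$ with $R \subset \Pi_a$ and $R \cap N \subset M$. Apply Corollary~\ref{decomp} over $X_1$. We obtain $\beta:\Pi' \to \Gamma$ lifting $\alpha$, where $N \subset \Pi' \subset \Pi_1$ and $\beta(R \cap \Pi') = K$.

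We claim that for every $t' \in T$ there is a $c(t') \in K$ with
\begin{equation} \label{conj}
\beta(\phi_\gamma(t',g)) = c(t')\,\psi(t',g)\,c(t')^{-1} \qquad \text{for all } g.
\end{equation}
Let $t \in T_i$ be the representative of the orbit of $t'$. By (3), the element $\gamma(t)^{-1}\gamma(t')$ lies in $\Pi_b \cap \Pi_1D_i$. Write it as $\pi_0d$ with $\pi_0 \in \Pi_1$ and $d \in D_i$. Then $d \in N\Pi_b \cap D_i$. By (2), after absorbing an element of $L_i$ into $\pi_0$, we may assume that $d \in \Pi_a$; and then $\pi_0 \in \Pi_a$ as well. Hence $\gamma(t') = \pi\gamma(t)d$ with $\pi \in \Pi_1 \cap \Pi_a$. Since $\alpha(\pi) = 1$, Corollary~\ref{decomp} gives a $c \in K$ such that
\[ \beta(\phi_\gamma(t',g)) = c\,\psi(t,dgd^{-1})\,c^{-1} \qquad \text{for all } g \in L_i. \]
By (1) and (3) we have $\psi(t,dgd^{-1}) = \psi(t,g) = \psi(t',g)$, which proves the claim. The two families of homomorphisms in \eqref{conj} are locally constant in $t'$, so we may take $c:T \to K$ to be locally constant.

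The map $\beta$ and the projection to $N/M$ define $\theta:N \to \hat\Gamma$. If $x \in R \cap \Pi'$ and $y \in N$, then $xyx^{-1}y^{-1} \in R \cap N \subset M$, and so
\[ \theta(xyx^{-1}) = \beta(x)\,\theta(y)\,\beta(x)^{-1}, \]
where $\beta(x) \in K \subset \hat\Gamma$. Therefore $K$ normalizes $\theta(N)$. By \eqref{conj}, $\theta(N)$ then contains the image in $\hat\Gamma$ of every factor of $\Phi$. So $\theta$ is surjective, and $\theta(M) = K$.

Choose a locally constant map $n:T \to M$ with $\theta(n(t)) = c(t)^{-1}$. Put $\gamma'(t) = n(t)\gamma(t)$ and $M' = \ker\theta$. Then $\theta\phi_{\gamma'}$ is the quotient map $\Phi \to \hat\Gamma$, so $(M',\gamma')$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Each of $N$ and $\Phi$ has at most $|k|$ open normal subgroups. List them all, with repetitions if necessary, in a sequence indexed by the ordinals less than $|k|$. Starting from $(N,\gamma_0)$ with $\gamma_0$ any section, we construct a chain of approximations $(M_\mu,\gamma_\mu)$, each refining the earlier ones.

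At a successor step, apply Lemma~\ref{forth} or Lemma~\ref{back} to the next subgroup on the list. This intersects $M_\mu$ with one open normal subgroup of $N$. At a limit ordinal $\mu \le |k|$, put $M_\mu = \bigcap_{\nu<\mu} M_\nu$. The cosets $M_\nu\gamma_\nu(t)$ define a continuous map $T \to M_\mu \backslash \Pi$, and we let $\gamma_\mu$ be a continuous lift of it to $\Pi$. This is a section, and $\Phi \to N/M_\mu$ is surjective by compactness. If $\mu < |k|$ then $M_\mu$ is thick, so the construction continues.

At $\mu = |k|$ we have $M_\mu = 1$. The map $\phi_{\gamma_\mu}$ is therefore surjective. Its kernel lies in every open normal subgroup of $\Phi$, so it is an isomorphism.
\end{proof}

In two important cases the factors can be made explicit.

\begin{cor} \label{points}
If $Z$ is finite, then $N$ is the free product of the local fundamental groups $\pi_1(U_i^h)$, with the copies of each indexed by the space $\pi_1(X)$. In particular, if $X$ is a smooth affine curve and $I$ is the absolute Galois group of $k((x))$, then
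\[ \pi_1(X-Z) \ \cong \ \Bigl(\coprod_{Z \times \pi_1(X)} I\Bigr) \rtimes \pi_1(X), \]
where the free factors are inertia groups.
\end{cor}

\begin{proof}
Here $X_i^h$ is strictly local, so $L_i = D_i$ and $T_i = \pi_1(X)$. By Theorem~\ref{ret}(b) with $G=1$, every connected Galois \'etale cover of $U_i^h$ is a component of the pullback of a finite \'etale cover of $U$. So $\pi_1(U_i^h) \to D_i$ is an isomorphism. For a curve, $\Pi \to \pi_1(X)$ splits because $\pi_1(X)$ is projective (see the proof of \cite[Theorem~5]{HS}).
\end{proof}

\begin{cor} \label{tame}
Let $Z$ be a smooth divisor in a smooth affine variety $X$, and let $\Pi^t$ be the quotient of $\Pi$ that classifies the covers that are tame along $Z$. Then the kernel of $\Pi^t \to \pi_1(X)$ is the free product of tame inertia groups indexed by $T$, each isomorphic to $\prod_{\ell \ne p} \Z_\ell$.
\end{cor}

\begin{proof}
Let $P_i \subset L_i$ be the image of the kernel of the map from $\pi_1(U_i^h)$ to its tame quotient. Then $P_i$ is normal in $D_i$, and the conjugates of the $P_i$ generate the kernel of $\Pi \to \Pi^t$. By Theorem~\ref{main} and the universal property, the group in question is $\coprod_i \coprod_{T_i} L_i/P_i$.

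In a connected normal Galois cover of $X_i^h$ that is \'etale over $U_i^h$ and tame along $Z_i$, the reduced inverse image of $Z_i$ is connected. It is also smooth, by Abhyankar's Lemma, and hence irreducible. So the tame inertia group at the generic point of $Z_i$ is normal in the tame fundamental group of $U_i^h$. By purity, the quotient is $\pi_1(X_i^h) = \pi_1(Z_i)$.

The map $\pi_1(Z_i) \to \pi_1(X)$ is injective. Indeed, by Theorem~\ref{split} with $W = Z_i$, a torsor on $Z_i$ under a finite group extends over some finite \'etale cover of $X$ after pulling back, and so is split by another such cover. Therefore $L_i/P_i$ is the image of the tame inertia group, and is a quotient of $\prod_{\ell \ne p} \Z_\ell$. Every ramification index prime to $p$ occurs along $Z_i$ by Corollary~\ref{snc}, so it is the whole group.
\end{proof}

We close with an example that shows the roles of the characteristic and of the cover $X'$. Let $X = \A^2$, and let $Z$ be the union of the two disjoint smooth curves $x=0$ and $xy=1$. The functions $x$ and $xy-1$ identify $U$ with $\mathbb G_m^2$. In characteristic zero, $N = \pi_1(U)$ is abelian and both inertia groups are non-trivial, so the conclusion of Theorem~\ref{main} is false. In characteristic $p$, the Galois covers of $U$ of degree prime to $p$ are still abelian. So if $\Gamma$ has order prime to $p$ and $g_1,g_2$ do not commute, the cover in Corollary~\ref{snc} does not exist over $X$ itself. Corollary~\ref{tame} says that such global relations among the inertia groups disappear on passing to the universal cover of $X$.

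\end{document}
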